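\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\fC}{\mathfrak C}
\newcommand{\ff}{\mathfrak f}
\newcommand{\rI}{\mathrm I}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm U}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\hol}{hol}
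\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}

\title{\large\bf Surgery Polygons, Toric Surfaces and $\SU(N)$-Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Culler, Daemi and Xie constructed a surgery exact $(N+1)$-gon in $\SU(N)$-instanton Floer homology for $N\le 4$, with coefficients in $\Z/2\Z$, and conjectured that it exists for every $N$. In this paper, the conjecture is proved, with integer coefficients. As an application, it is shown that the dimension of the Floer homology of $n$-surgery on a knot, over any field, is eventually a quasi-polynomial in $n$ of degree at most $N-1$. The main new step is the construction of families of conformally K\"ahler metrics on toric surfaces, parametrized by associahedra, for which every anti-self-dual connection is unobstructed.
\end{abstract}

\tableofcontents

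\section{Introduction}

Floer's exact triangle relates the instanton homology groups of three Dehn fillings of a 3-manifold with torus boundary \cite{Fl,BD}. On Euler characteristics it recovers Casson's surgery formula, by which the Casson invariant of $1/n$-surgery on a knot is a linear function of $n$.

Kronheimer and Mrowka extended instanton homology to bundles of higher rank \cite{KM}. A pair $(Y,\gamma)$ of a closed 3-manifold and a 1-cycle is {\it $N$-admissible} if the intersection number of $\gamma$ with some closed oriented surface is coprime to $N$. Such a pair has a Floer complex $\fC^N_*(Y,\gamma)$, finitely generated and free over $\Z$, with homology $\rI^N_*(Y,\gamma)$.

Culler, Daemi and Xie discovered that in rank $N$ the triangle should be replaced by a polygon with $N+1$ vertices. They constructed it for $N\le4$ over $\Z/2\Z$ \cite[Theorem 1.6]{CDX}. They conjectured that it exists for all $N$ \cite[Conjecture 1.7]{CDX}, and expected it to exist over any ring. The later progress known to us concerns $N=2$, where the polygon is the distance-two surgery triangle. Daemi, Miller Eismeier and Lidman established that triangle for homology spheres \cite{DML}, and Li and Ye obtained a version over any ring \cite{LY}. Here we construct the polygon for all $N$ and over the integers.

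\subsection{Statement of Results}

Let $\cY$ be a compact connected oriented 3-manifold with torus boundary, and let $w$ be a 1-cycle in its interior. Choose curves $\lambda,\mu\subset\partial\cY$ with $\lambda\cdot\mu=1$. Write $Y_j$ for the Dehn filling along $\lambda+j\mu$, and $K_j$ for the core of the solid torus, oriented like $\mu$. For a subset $S$ of $[N]=\{0,\dots,N-1\}$, let $\sigma_S$ be the sum of its elements, and put $\gamma_S=w+\sigma_SK_{|S|}$.

\begin{theorem}\label{main}
Let $N\ge2$, and suppose that $(Y_{|S|},\gamma_S)$ is $N$-admissible for every $S\subseteq[N]$. Then there is an exact $(N+1)$-gon over $\Z$ with vertices
\[
 C_j=\bigoplus_{|S|=j}\fC^N_*(Y_j,\gamma_S),\qquad 0\le j\le N,
\]
where $C_j$ carries $(-1)^j$ times the Floer differential. The maps between consecutive vertices are the maps induced by the cobordisms of \cite{CDX}, up to a sign on each component and in each mod $2$ degree.
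\end{theorem}

Exact polygons are defined in Section \ref{algebra}. They are preserved by change of coefficients, so reduction mod $2$ proves the conjecture. The total complex of an exact polygon is contractible, and filtering it by $j$ gives the following.

\begin{cor}
Under the same hypothesis, and over any ring, there is a spectral sequence from $\bigoplus_S\rI^N_*(Y_{|S|},\gamma_S)$ to zero, and one from $\bigoplus_{S\ne\emptyset}\rI^N_*(Y_{|S|},\gamma_S)$ to $\rI_*^N(Y_0,w)$.
\end{cor}

The polygon was proposed as a categorification of a Casson type formula, saying that an Euler characteristic is a polynomial of degree less than $N$ in the surgery coefficient. It turns out that the dimensions themselves eventually behave in this way.

\begin{theorem}\label{growth}
Suppose that $(Y_n,w+sK_n)$ is $N$-admissible for all integers $n$ and $s$. Let $\F$ be a field and put
\[
 b_s(n)=\dim_\F\rI^N_*(Y_n,w+sK_n;\F).
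\]
For $n\gg0$, each $b_s(n)$ is a quasi-polynomial of period $N$ and degree at most $N-1$, and $\sum_{s\in[N]}b_s(n)$ is a polynomial. The same holds for $n\ll0$.
\end{theorem}

Both theorems apply to any framed knot in any closed 3-manifold, after taking the connected sum with $T^3$ and letting $w$ be a circle factor. In this setting Daemi, Iida and Scaduto show that framed instanton homology has Euler characteristic $|H_1(Y)|^{N-1}$ \cite{DIS}, so the degree $N-1$ is attained. For $N=2$ and knots in $S^3$, sharper formulas for framed instanton homology are due to Baldwin and Sivek over $\C$ \cite{BS}, and to Li and Ye over any field \cite{LY}.

\subsection{Outline of Contents}

The plan of the proof is that of \cite{CDX}, which builds on \cite{KMOS}. The maps of the polygon count instantons over associahedra of metrics. The faces on which a lens space is stretched should contribute zero in total, and the face on which $S^1\times S^2$ is stretched should contribute an isomorphism. The cobordisms, the relevant completely reducible connections, their index formula and the subdivision of a simplex by their holonomies all come from \cite{CDX}. The restriction $N\le4$ arises there when partially reducible solutions are excluded on the piece bounded by $S^1\times S^2$.

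Our observation is that this piece is a toric surface ruled over $\C$, and that the associahedron can be realized by K\"ahler metrics on it. Sections \ref{topology} and \ref{geometry} construct these metrics, which also replace the Gibbons--Hawking metrics of \cite{CDX}. In Section \ref{asd} we show that all their ASD connections are unobstructed, whatever their rank and stabilizer. The holonomy map of \cite{CDX} becomes a linear function of the normalized K\"ahler class. Section \ref{floer} treats orientations and proves both theorems.

Several standard ideas are borrowed. The splitting of the obstruction space on a K\"ahler surface is explained in \cite[Section 6.4]{DK}. Proving that it vanishes by restriction to rational curves is familiar from the theory of framed bundles \cite{Na}; see \cite[Lemma 8.3]{KS} for a related statement on ALE spaces. We choose signs by a cocycle argument on the cube, as in \cite{ORS}.

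\subsection{Conventions}

Admissibility always has the meaning given above. In particular, homology spheres are not included when $N=2$. A cycle $c$ of codimension two determines a line bundle $L(c)$, and we work on a $\U(N)$-bundle $E$ with determinant $L(c)$. Connections induce a fixed connection on the determinant, and gauge transformations have determinant one. The words {\it flat} and {\it ASD} refer to the trace-free part of the curvature, and ASD connections have finite energy. References to \cite{CDX} follow the arXiv numbering.

\section{Homological Algebra of Polygons and Cubes}\label{algebra}

\subsection{Exact Polygons}

The following definition reduces mod $2$ to that of \cite{CDX}.

\begin{definition}
An {\it exact $n$-gon} consists of complexes $(C_j,f^j_j)$, $j\in\Z$, and homomorphisms $f^j_k:C_j\to C_k$ for $0<k-j\le n$, all periodic with period $n$, such that
\begin{equation}\label{gon}
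 \sum_{j\le i\le k}f^i_kf^j_i=\begin{cases}0&k-j<n,\\ 1&k-j=n.\end{cases}
\end{equation}
\end{definition}

For an endomorphism $\Phi$ of $C=C_0\oplus\dots\oplus C_N$, write $\Phi^j_k$ for its component $C_j\to C_k$. Call $\Phi$ {\it filtered} if $\Phi^j_k=0$ for $k<j$.

\begin{lemma}\label{detect}
Let $D$ and $D'$ be filtered differentials on $C$, and let $H$ be an endomorphism of $C$. Suppose that $\Phi=D'H+HD$ is filtered and that each $\Phi^j_j$ is invertible. Then the maps
\[
 f^j_k=D^j_k\quad(j\le k),\qquad f^j_{k+N+1}=(\Phi^{-1}H)^j_k\quad(k\le j),
\]
where $0\le j,k\le N$, define an exact $(N+1)$-gon. Moreover, $f^N_{N+1}=(\Phi^0_0)^{-1}H^N_0$.
\end{lemma}

\begin{proof}
The map $\Phi$ has a filtered inverse, which gives the last claim. Since $D'\Phi=\Phi D$, the map $h=\Phi^{-1}H$ satisfies $Dh+hD=1$. The identities \eqref{gon} are the components of $D^2=0$, together with the components of $Dh+hD=1$ from $C_j$ to $C_k$ for $k\le j$.
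\end{proof}

\subsection{Acyclic Cubes}

\begin{lemma}\label{hilbert}
Let $M=\bigoplus M_{n,s}$ be a vector space over $\F$, graded by $\Z\times\Z/N$ with finite dimensional summands. For $S\subseteq[N]$, let $f_S$ be an endomorphism of degree $(|S|,\sigma_S)$. Take commuting variables $\xi_a$, $a\in[N]$, with $\xi_a^2=0$, and put $\xi_S=\prod_{a\in S}\xi_a$. Suppose that $\sum_Sf_S\xi_S$ is an acyclic differential on $\bigoplus_SM\xi_S$.

Then, for $n\gg0$, $\dim H(M_{n,s},f_\emptyset)$ is a quasi-polynomial in $n$ of period $N$ and degree at most $N-1$, and its sum over $s$ is a polynomial.
\end{lemma}

\begin{proof}
Let $M^+$ be the part of $M$ with $n\ge0$, and give $\xi_a$ the degree $-(1,a)$. For $B\subseteq[N]$, let $H_B$ be the homology of $\bigoplus_{S\subseteq B}M^+\xi_S$ with respect to $D_B=\sum_{S\subseteq B}f_S\xi_S$. For $a\notin B$, write $D_{B\cup\{a\}}=D_B+x_a\xi_a$. The identities $D_{B\cup\{a\}}^2=0$ and $D_{B\cup\{a,b\}}^2=0$ show that the $x_a$ act on $H_B$, and that distinct ones anticommute there. So $H_B$ is a graded module over
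\[
 R_B=\F\langle x_a\mid a\notin B\rangle/(x_ax_b+x_bx_a\mid a\ne b).
\]
This ring is finite over the polynomial ring in the $x_a^2$, hence Noetherian.

We show by descending induction that $H_B$ is finitely generated. By hypothesis $H_{[N]}$ lives in degrees $-N\le n<0$, so it is finite dimensional. The exact sequence of a mapping cone embeds $H_B/x_aH_B$ in $H_{B\cup\{a\}}$ as an $R_{B\cup\{a\}}$-module. Thus $H_B/x_aH_B$ is finitely generated, and so is $H_B$, because its degrees are bounded below.

Now apply the usual induction on the kernels and cokernels of the $x_a$ to $H_\emptyset$. It shows that the Hilbert series of $H_\emptyset$, in variables $t,u$ with $u^N=1$, is a polynomial divided by $\prod_a(1-u^at)$. This denominator divides $(1-t^N)^N$, and it equals $(1-t)^N$ at $u=1$.
\end{proof}

\section{Topology of the Surgery Cobordisms}\label{topology}

\subsection{Cobordisms and Toric Surfaces}

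Regard $\partial\cY$ as a compact torus $\TT$ with lattice $H_1(\partial\cY)$. For $0\le j\le N$, put
\[
 v_j=\lambda+j\mu,\qquad v_{j+N+1}=-v_j,\qquad (Y_{j+N+1},K_{j+N+1})=(Y_j,K_j).
\]
This cyclic notation is in force until Subsection \ref{proof-growth}. If $0<k-j\le N+1$, then
\begin{equation}\label{dets}
 v_j\cdot v_k=\begin{cases}N+1-(k-j)&j\le N<k,\\ k-j&\text{otherwise.}\end{cases}
\end{equation}
So the vectors $v_j$ turn in a fixed direction, and $N+1$ steps make half a turn. An {\it index set} is a subset $J=\{j_0<\dots<j_m\}$ of $\{0,\dots,2N+1\}$, with $m\ge1$, whose {\it length} $\ell(J)=j_m-j_0$ is at most $N+1$. It is {\it full} if $\ell(J)=m$.

Remove $m$ points from the bottom of the strip $\R\times[0,1]$, and label the remaining intervals by the elements of $J$. We view the result as a polygon with $m+2$ sides and with its corners deleted. Multiply it by $\TT$, collapse the circles of slope $v_j$ over the side $j$, and attach $\R\times\cY$ along the top side. This gives a 4-manifold $W_J$. It has an incoming end $Y_{j_0}$, an outgoing end $Y_{j_m}$, and a middle end $M^j_k$ for each pair $j<k$ of consecutive elements of $J$. Here $M^j_k$ is a lens space of order $v_j\cdot v_k$ (possibly $S^3$) if $k-j\le N$, and is $S^1\times S^2$ if $k-j=N+1$.

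For full $J$, the manifold $W_J$ is the interior of the cobordism $W^{j_0}_{j_m}$ of \cite[Section 3]{CDX}. At the other extreme,
\begin{equation}\label{V}
 V_l:=W_{\{l,l+N+1\}}=(\R\times Y_l)\setminus(\{0\}\times K_l).
\end{equation}

Let $Z_J$ be the smooth toric surface whose fan consists only of the rays through $v_j$, $j\in J$; see \cite{Fu} for toric surfaces. Write $\Sigma_j$ for the divisor of $v_j$. The quotient $Z_J/\TT$ is a polygon with deleted corners, whose sides are labeled by $J$. Using the positive real points as a section, $Z_J$ is recovered from it by the collapsing construction above. There are characters $\pi$ and $u$ with
\begin{equation}\label{chars}
 \dv(\pi)=\sum_j(v_{j_0}\cdot v_j)\Sigma_j,\qquad \dv(u)=\sum_{j\le N}\Sigma_j-\sum_{j>N}\Sigma_j.
\end{equation}

The surface $Z_{j,k}:=Z_{\{j,k\}}$ is a cylinder $\R\times M^j_k$ with coordinate $t$, of one of two types.
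\begin{itemize}
\item {\it Conical type}, $k-j\le N$. Then $Z_{j,k}$ is the quotient of $\C^2\setminus0$ by a free diagonal action of a finite cyclic group. We put $t=\log r$, where $r$ is the radius.
\item {\it Ruled type}, $k-j=N+1$. Then $(\pi,u)$ identifies $Z_{j,k}$ with $\C^*\times\PP^1$. We write $\pi=e^{t+i\theta}$, and denote a fiber of $\pi$ by $\ff$.
\end{itemize}
For $j<k$ in $J$, the cylinder $Z_{j,k}$ is an open subset of $Z_J$. The {\it outer end} of $Z_J$ is the end $t\to\infty$ of $Z_{j_0,j_m}$, and it determines the type of $Z_J$. The {\it inner ends} are the ends $t\to-\infty$ of the $Z_{j,k}$, for consecutive $j<k$.

If $|J|\ge3$, then $H^1(Z_J;\Z)=0$ and all inner ends are conical. Adding their vertices gives a toric orbifold $\overline Z_J$. The $\Sigma_j$ with $j_0<j<j_m$ close up in it, and we call them the {\it compact curves}.

An arc joining two non-adjacent sides of one of our polygons determines a 3-manifold, called a {\it cut}. The arc from the top side to the side $j$ gives the {\it vertical cut} $Y_j$, which divides $W_J$ into two manifolds of the same kind. The arc from $j$ to $k$ gives the cut $M^j_k$. It divides $W_J$ into $W_{J\setminus(j,k)}$ and $Z_{J\cap[j,k]}$, and it divides $Z_J$ into $Z_{J\setminus(j,k)}$ and $Z_{J\cap[j,k]}$.

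The orientation of $W_J$ induces the complex orientation on all these toric pieces. Indeed, by \eqref{dets} it suffices to check one of them, and the sphere in the composite cobordism $Y_0\to Y_1\to Y_2$ has square $-2$.

\subsection{Paths and Cycles}

Replacing the complex structures by their conjugates if necessary, we may assume that $\Sigma_j$ is oriented as $\R\times K_j$ for $j\le N$. It then has the opposite orientation for $j>N$. Integers $s_j$, $j\in J$, determine the 2-cycle
\[
 c=\R\times w+\sum_{j\le N}s_j\Sigma_j-\sum_{j>N}s_j\Sigma_j
\]
in $W_J$, which meets $Y_j$ in $w+s_jK_j$. Its restriction to a piece of $W_J$ involves only the $s_j$ indexed by that piece.

A {\it path} $q$ of length $m\le N+1$ is a sequence $S_l,\dots,S_{l+m}$ of subsets of $[N]$, with indices in $\{0,\dots,2N+1\}$, such that $|S_j|\equiv j$ mod $N+1$ and
\[
 S_j=S_{j-1}\sqcup\{a_j\}\qquad\text{for }j\ne N+1.
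\]
The step with $j=N+1$, from $[N]$ to $\emptyset$, is the {\it connecting edge}. The other steps are {\it ordinary edges}, with {\it labels} $a_j$. A path of positive length determines a full index set and the cycle with $s_j=\sigma_{S_j}$.

Two paths {\it differ by a square at $j$} if one is obtained from the other by exchanging $a_j$ and $a_{j+1}$. A path of length $N+1$ is a {\it loop} if $S_l=S_{l+N+1}$, or equivalently if its $N$ labels are distinct. Any two loops based at the same set are related by a sequence of squares.

Suppose that $J=\{l,\dots,k\}$ is full, with either $k\le N$ or $k=l+N+1$. For each ordinary edge define
\[
 e_j=\Sigma_j+\dots+\Sigma_{\min(k,N)}\quad(j\le N),\qquad e_j=\Sigma_{N+1}+\dots+\Sigma_{j-1}\quad(j>N+1).
\]
In the ruled case put also $\Sigma_\infty=\Sigma_{N+1}+\dots+\Sigma_k$. Comparing coefficients gives the following equalities of divisors on $Z_J$, with $\Sigma_\infty$ omitted in the conical case:
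\begin{equation}\label{divisor}
 \dv(\pi)=\sum_je_j,\qquad c=s_l\dv(u)+\sum_ja_je_j+(s_l-s_k)\Sigma_\infty.
\end{equation}
By \eqref{chars}, the $e_j$ and $\Sigma_\infty$ generate $H^2(Z_J;\Z)$, and the only relation is $\sum e_j=0$. On $\ff$, the class $e_j$ has degree $0$ and $\Sigma_\infty$ has degree $1$.

Let $M$ denote the lens space $M^l_k$ in the conical case and $M^N_{N+1}$ in the ruled case. Every other lens space end of $Z_J$ is $S^3$. All the $L(e_j)$ restrict to the same flat line bundle $\zeta$ on $M$, and $\zeta$ generates $H^2(M;\Z)$. As in \cite{CDX}, we shall impose on $M^N_{N+1}$ the flat connection
\[
 \chi=1\oplus\zeta\oplus\dots\oplus\zeta^{N-1}.
\]

\section{Geometry of the Surgery Cobordisms}\label{geometry}

\subsection{Model Metrics}

Each $Z_{j,k}$ has a $\TT$-invariant cylindrical metric $g_0$ which is conformal to a K\"ahler metric $\omega_0$. In the conical case, $\omega_0$ is Euclidean and $g_0$ is $r^{-2}$ times it. In the ruled case, both are the product metric with K\"ahler form $dt\wedge d\theta+\omega_{\PP^1}$, where $\PP^1$ is round.

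\begin{definition}
Let $|J|\ge3$. A {\it model metric} consists of a $\TT$-invariant K\"ahler form $\omega$ on $\overline Z_J$, a $\TT$-invariant metric $g$ on $Z_J$ conformal to it, and disjoint parametrizations of the ends by half-cylinders, subject to the following conditions.
\begin{itemize}
\item[(i)] An inner end is parametrized by $\{t\le0\}\subset Z_{j,k}$, through the action of an element of the positive real torus $\R_{>0}^2$. The outer end is parametrized by $\{t\ge0\}\subset Z_{j_0,j_m}$, through a translation in $t$.
\item[(ii)] These parametrizations pull $g$ back to $g_0$, and $\omega$ back to constant multiples of $\omega_0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{contractible}
Model metrics exist, and any compact family of them can be contracted to a point.
\end{lemma}

\begin{proof}
The forms $\omega$ that occur are those which have constant coefficients in the orbifold chart near each vertex, and are multiples of $\omega_0$ near infinity. They form a convex set. Given $\omega$, the parametrization of each end is determined up to translation, and any translate sufficiently far along the end is allowed. The remaining choice of conformal factor is convex. So we can contract a compact family by first moving the parametrizations far out and then interpolating linearly.

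It remains to find one such $\omega$. Since $\overline Z_J$ is open in a projective toric orbifold, it has an invariant K\"ahler form $\omega'$. Near a vertex, an invariant potential has the form $c_1|z_1|^2+c_2|z_2|^2+O(r^4)$. Cutting off the last term on a small ball makes $\omega'$ constant there.

An exact invariant $(1,1)$-form on $Z_{j_0,j_m}$ has an invariant potential, obtained by integrating a suitably normalized moment map. So on this cylinder $\omega'=dd^c\phi$ in the conical case, and $\omega'=\kappa\,\omega_{\PP^1}+dd^c\phi$ with $\kappa>0$ in the ruled case. Put $\omega''=\omega'-dd^c(\rho\phi)$, where $\rho(t)$ increases from $0$ for $t\le0$ to $1$ for $t\ge1$.

In the conical case, add to $\omega''$ a large multiple of $dd^cb(r^2)$, where $b$ is convex, constant near $0$, and of slope one on $[1,\infty)$. In the ruled case, $\omega''$ is positive on the fibers. Add $b(t)\,dt\wedge d\theta$, where $b\ge0$ vanishes for $t\ll0$, is large on $[0,1]$, is positive for $t\ge0$, and equals $\kappa$ for $t\gg0$. In both cases the result is a K\"ahler form of the required kind.
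\end{proof}

\begin{lemma}\label{glue-metrics}
Suppose that a cut divides $Z_J$ into $Z_{J'}$ and $Z_{J''}$, where the outer end of $Z_{J''}$ meets an inner end of $Z_{J'}$. Gluing model metrics on the two pieces along a neck of length $L$ gives a model metric on $Z_J$. As $L\to\infty$, the areas of the compact curves of $Z_{J''}$ tend to zero, and the areas of the other compact curves tend to their areas in $Z_{J'}$.
\end{lemma}

\begin{proof}
The neck is conical, so translation along it is the action of an element of $\R^2_{>0}$. Hence the gluing map is the action of such an element. Applying this element to $Z_{J''}$ identifies the glued manifold with $Z_J$, holomorphically and equivariantly. The two K\"ahler forms agree on the neck once the one on $Z_{J''}$ is multiplied by a constant times $e^{-2L}$. All the claims follow.
\end{proof}

\subsection{Associahedra of Metrics}

A polygon with $n$ sides determines an associahedron of dimension $n-3$, whose faces correspond to sets of disjoint cuts. Each face is the product of the associahedra of the pieces. The faces have mutually compatible collars, with one coordinate in $(L_0,\infty]$ for each cut \cite[Subsection 4.2]{CDX}. For $|J|=m+1$ we obtain $\cK(W_J)$ of dimension $m-1$, and $\cK(Z_J)$ of dimension $m-2$. A superscript $\circ$ denotes the interior.

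\begin{prop}\label{families}
There are smooth families of model metrics on the $Z_J$, and of metrics with cylindrical ends on the $W_J$, parametrized by the interiors of their associahedra, with the following properties.
\begin{itemize}
\item[(i)] Near each face, the family is obtained by gluing the families on the pieces, with the collar coordinates as neck lengths.
\item[(ii)] The families for $J$ and $J+N+1$ agree.
\end{itemize}
\end{prop}

\begin{proof}
Fix metrics on the $Y_j$, use $g_0$ on the middle ends, and argue by induction on $|J|$. Gluing is associative, so (i) consistently defines a family near the boundary of the associahedron. For $Z_J$ it consists of model metrics by Lemma \ref{glue-metrics}. After shrinking the collars, it extends inward by Lemma \ref{contractible}.

For $W_J$, each glued manifold is built from a polygon in the same way as $W_J$ is. Consider the identifications of this polygon with the fixed one which preserve the sides, are standard on the ends, and are products near the top side. They lift to the 4-manifolds and preserve the cycles. They form a contractible space by Smale's theorem \cite{Sm}, as in \cite[Subsection 4.4]{CDX}. So the glued family can be regarded as a family of metrics on the fixed manifold $W_J$, and it extends inward by convexity.

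For (ii), note that $W_{J+N+1}=W_J$. The corresponding map $Z_J\to Z_{J+N+1}$ is $z\mapsto1/\bar z$ on the open orbit. It is anti-holomorphic and carries model metrics to model metrics, so we use it to transport the choices.
\end{proof}

\begin{lemma}\label{degree}
Let $J$ be full of length $N+1$. The areas of the $N$ compact curves, up to scale, define a proper map of degree $\pm1$ from $\cK(Z_J)^\circ$ to the open $(N-1)$-simplex.
\end{lemma}

\begin{proof}
By Lemma \ref{glue-metrics}, the map extends continuously to $\cK(Z_J)$. It sends the facet of the cut $M^j_k$ into the face of the simplex on which the coordinates indexed by $j<i<k$ vanish. The linear homotopy between two maps with this property preserves boundaries, so they all have the same degree. One of them is the forgetful map of \cite[Subsection 4.2]{CDX}, which records the $N$ gaps in an arrangement of $N+1$ points on a line. It is a diffeomorphism on interiors.
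\end{proof}

\section{Anti-Self-Dual Connections on Toric Surfaces}\label{asd}

\subsection{Flat Limits and Indices}

Write $\Gamma_A$ for the stabilizer of a connection $A$, and $h^0(A)$ for its dimension. For a flat connection $\eta$, let $h^1(\eta)=\dim H^1(\operatorname{ad}\eta)$. On a lens space, $\eta$ is a sum of line bundles and $h^1(\eta)=0$.

On $S^1\times S^2$, flat connections exist only if the degree of $E$ on $S^2$ is divisible by $N$. After twisting by a line bundle and trivializing the determinant, their holonomies $\exp(2\pi i\operatorname{diag}(\theta_r))$ identify them with the simplex
\[
 \Delta=\Big\{\theta_1\ge\dots\ge\theta_N\ge\theta_1-1,\ \sum\theta_r=0\Big\}.
\]
Its barycentric coordinates are $y_0=1-\theta_1+\theta_N$ and $y_r=\theta_r-\theta_{r+1}$ for $0<r<N$. We have $h^1=h^0$ on $\Delta$, and $h^0=N-1$ exactly on $\Delta^\circ$. For loops, we trivialize the determinant using the term $s_l\dv(u)$ in \eqref{divisor}. This trivialization is the same for all loops with a given base. On every $M^j_k$, the group $\Gamma_\eta$ is connected and contains a maximal torus.

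ASD connections converge exponentially to flat connections on these ends \cite{MMR,Ta,Do}. Let $\cD_A=d_A^*+d_A^+$, acting on Sobolev spaces with a small exponential weight that forces decay on every end, and let $\ind(A)$ be its index. On $Z_J$ we also use the operator $\widehat\cD_A$ for which the weight on the outer end is reversed. If $\eta$ is the limit of $A$ on that end, its index is
\begin{equation}\label{I}
 I(A)=\ind(A)+h^0(\eta)+h^1(\eta).
\end{equation}
With these conventions the weights match across every cut, so indices add under gluing \cite[Chapter 3]{Do}.

\subsection{A Vanishing Theorem}

\begin{theorem}\label{vanishing}
Give $Z_J$ a model metric, or the metric $g_0$ if $|J|=2$. Let $A$ be an ASD connection with limit $\eta$ on the outer end. Then $\widehat\cD_A$ is surjective, and
\[
 I(A)=\dim\ker\cD_A+\nu\,\big(h^0(\eta)-h^0(A)\big),
\]
where $\nu=1$ in the conical case and $\nu=2$ in the ruled case.
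\end{theorem}

\begin{proof}
The cokernel of $\cD_A$ consists of the bounded solutions of $d_A\xi+d_A^*\psi=0$, where $\xi$ is a 0-form and $\psi$ is a self-dual 2-form with values in $\mathfrak{su}(E)$. On each end, such a solution converges exponentially to a translation invariant one. Thus $\xi$ tends to a parallel section. The form $\psi$ tends to zero on a conical end, and to a parallel section times $\omega_0$ on a ruled end.

Since $A$ is ASD, we have $d_A^*d_A\xi=0$. Integration by parts shows that $\xi$ is parallel, and hence $d_A\psi=0$. This equation is conformally invariant, so from now on we use the K\"ahler metric.

On a conical inner end, the curvature and $\psi$ are in $L^2$, a conformally invariant condition. By Uhlenbeck's removable singularities theorem, the adjoint connection extends smoothly over the origin of the orbifold chart. There $d_A\psi=0$ holds weakly, because a point in dimension four has cut-off functions whose gradients tend to zero in $L^2$. So $\psi$ also extends smoothly.

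Write $\psi=f\omega+\varphi+\bar\varphi$, with $\varphi$ of type $(2,0)$. The $(2,1)$-part of $d_A\psi=0$ is
\begin{equation}\label{21}
 \partial_Af\wedge\omega+\bar\partial_A\varphi=0.
\end{equation}
The curvature is a primitive $(1,1)$-form, so applying $\bar\partial_A$ gives $d_A^*d_Af=0$. In the conical case $f=O(r^{-2})$ at infinity, and the maximum principle gives $f=0$. In the ruled case, integration by parts shows that $f$ is parallel. In both cases \eqref{21} says that $\varphi$ is a holomorphic section of $\Lambda^{2,0}\otimes\End_0E$. We show that $\varphi$ vanishes on an open set, and therefore everywhere.

In the ruled case, $\Lambda^{2,0}$ restricts to a fiber on the outer end as $\mathcal O(-2)$, with a fixed negative curvature. The curvature of $\End_0E$ tends to zero along the end. So the tensor product has negative curvature on all distant fibers, and $\varphi$ vanishes on them.

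In the conical case, lift to the complement of a ball in $\C^2$, and write $\varphi=s\,dz_1\wedge dz_2$. Then $s\to0$ at infinity. In a suitable gauge the adjoint connection is $d+a$, with $|a|=O(r^{-1-\delta})$ for some $\delta>0$. On a line $z_2=\text{const}$, with $R=|z_2|$ large, we have $\bar\partial s=-a^{0,1}s$. The Cauchy integral formula on this line gives
\[
 \sup|s|\le C\sup|s|\cdot\sup_{z}\int_{\C}\frac{d^2z_1}{(R+|z_1|)^{1+\delta}\,|z_1-z|}\le C'R^{-\delta}\sup|s|.
\]
Hence $s=0$ when $R$ is large.

The cokernel of $\cD_A$ therefore consists of the pairs $(\xi,f\omega)$ with $\xi$ and $f$ parallel, where $f=0$ in the conical case. Its dimension is $\nu h^0(A)$, and the formula follows from \eqref{I}. The cokernel of $\widehat\cD_A$ consists of those pairs which decay on the outer end, so it is zero.
\end{proof}

Call an ASD connection {\it rigid} if $I(A)=0$.

\begin{cor}\label{rigid}
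We always have $I(A)\ge0$. If $A$ is rigid, then $\widehat\cD_A$ is invertible, $\Gamma_A=\Gamma_\eta$, and $A$ is a sum of $\U(1)$-connections. If $|J|=2$ and $A$ is not flat, then $I(A)\ge2$.
\end{cor}

\begin{proof}
The group $\Gamma_A$ is a subgroup of $\Gamma_\eta$, which is connected and contains a maximal torus. This gives the first two claims. On a cylinder, contracting the curvature of a non-flat solution with $\partial_t$ gives a non-zero element of $\ker\cD_A$. Moreover $h^0(A)<h^0(\eta)$, since otherwise $A$ would be abelian, and a cylinder carries no non-zero $L^2$ harmonic forms.
\end{proof}

\subsection{Completely Reducible Connections}

Let $|J|\ge3$. The manifold $Z_J$ is negative definite with $b_1=0$. So a line bundle on it, of degree zero on $\ff$ in the ruled case, has a connection with $L^2$ anti-self-dual curvature, unique up to gauge \cite[Subsection 5.3]{CDX}. We write $\omega(\,\cdot\,)$ for the area of a combination of compact curves.

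\begin{lemma}\label{holonomy}
Let $Z_J$ be ruled, and let $b$ be an integral combination of its compact curves. Trivialize $L(b)$ on the outer end by its canonical section. The limit of its ASD connection has holonomy $\exp(2\pi i\,\omega(b)/\omega(\ff))$, and this is the logarithm determined by the trivialization. Here the orientation of $S^1$ is fixed independently of $b$ and $\omega$.
\end{lemma}

\begin{proof}
Take a connection $B_0$ on the orbifold line bundle $L(b)$ which is trivial on the outer end. Then $\frac i{2\pi}\int F_{B_0}\wedge\omega=\omega(b)$. If $B_0+a$ is ASD, then $(F_{B_0}+da)\wedge\omega=0$. By Stokes' theorem, $\int da\wedge\omega$ is $\omega(\ff)$ times the limit of $\int_{S^1}a$, up to a universal sign.
\end{proof}

\begin{cor}\label{irrational}
Suppose that a rigid connection on a ruled $Z_J$ has a limit whose coordinates $y_0,\dots,y_{N-1}$ are linearly independent over $\Q$. Then $J$ is full.
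\end{cor}

\begin{proof}
The quotient of any two of its line bundle summands has degree zero on $\ff$. After subtracting a multiple of $\dv(u)$, it is represented by a combination of compact curves. The fiber $\ff$ is also homologous to such a combination, namely $\dv(\pi)$. So all the $y_r$ lie in the rational span of the $|J|-2$ numbers $\omega(\Sigma_j)/\omega(\ff)$, and $|J|-2\ge N$.
\end{proof}

Let $q$ be a loop, or a path of length at least two with indices at most $N$. By \eqref{divisor}, we can write
\begin{equation}\label{Bq}
 E=L_1\oplus\dots\oplus L_N,\qquad L_r=L\Big(\sum_{a_j\ge r}e_j\Big)
\end{equation}
on $Z_J$. Let $B_q(g)$ be the corresponding ASD connection for $g\in\cK(Z_J)^\circ$. For paths with indices greater than $N$, define it by periodicity. In the conical case its outer limit depends only on the set of labels. For a loop, its limit on $M^N_{N+1}$ is $\chi$, and we denote its outer limit by $\hol_q(g)\in\Delta$.

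\begin{prop}\label{classify}
The connections $B_q(g)$ are rigid. Moreover:
\begin{itemize}
\item[(i)] If $q$ consists of two ordinary edges, then $B_q$ is the only rigid connection for $q$.
\item[(ii)] If $q$ is a loop, then $\hol_q(g)$ lies in $\Delta^\circ$ and has coordinates $y_{a_j}=\omega(e_j)/\omega(\ff)$.
\item[(iii)] If a path $q$ of length $N+1$ admits a rigid connection with outer limit in $\Delta^\circ$, then $q$ is a loop and the connection is $B_q(g)$.
\end{itemize}
\end{prop}

\begin{proof}
The numbers $\omega(e_j)/\omega(\ff)$ are positive and have sum one, by \eqref{divisor}. So (ii) follows from Lemma \ref{holonomy} and \eqref{Bq}.

Let $m$ be the number of ordinary edges. Consider a sum $B$ of ASD line bundles with classes $\sum_jn_r^je_j$, where $n_r\in\Z^m$. Write $[n]$ for the sum of the entries of a vector $n$. Using $\sum e_j=0$, we may assume $0\le[n_r]<m$. The limit of $B$ on $M$ is $\chi'=\bigoplus\zeta^{[n_r]}$. The index formula of \cite[Lemma 5.18 and Remark 5.29]{CDX}, which holds in all ranks, is
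\begin{equation}\label{index}
 \ind(B)=\sum_{r,s}\Big(|n_r-n_s|^2-\big|[n_r-n_s]\big|\Big)-h^0(\chi')-h^0(\beta).
\end{equation}
Here $\beta$ is the limit on $S^1\times S^2$, and the last term is absent in the conical case.

In the conical case, $I(B)$ is the sum in \eqref{index}. It vanishes exactly when each $n_r-n_s$ is, up to sign, a vector of zeros and ones. This holds for $B_q(g)$. For $m=2$ it forces the degrees of the summands on the compact curve to differ by at most one. Their sum then determines them, which proves (i).

In the ruled case, the existence of $\beta$ forces $N$ to divide $s_l-s_k$. We remove the last term of \eqref{divisor} by twisting with a line bundle. If $\beta\in\Delta^\circ$, then the $n_r$ are distinct and $h^0(\beta)=N-1$. Now \eqref{I} and \eqref{index} give
\[
 I(B)=\sum_{r\ne s}\Big(|n_r-n_s|^2-\max\big(1,\big|[n_r-n_s]\big|\big)\Big).
\]
Each term is non-negative. It vanishes exactly when $n_r-n_s$ is, up to sign, a non-zero vector of zeros and ones. So $B_q(g)$ is rigid.

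Conversely, a rigid connection is a sum of line bundles by Corollary \ref{rigid}. By the last paragraph we may order them so that $[n_r]=N-r$. There is then a bijection $b$ from the ordinary edges to $[N]$ such that $n_r-n_N$ is the indicator vector of $\{j\mid b_j\ge r\}$. Taking determinants, the vector $a$ of labels equals $b+Nn_N$ modulo $(1,\dots,1)$. Hence the labels are distinct, and $q$ is a loop. Comparing sums gives $a=b+Nn_N$, so $a=b$ and $n_N=0$.
\end{proof}

For a loop $q$, let $\Delta_q\subset\Delta^\circ$ be the open simplex
\[
 y_{a_{l+1}}>\dots>y_{a_N},\qquad y_{a_{N+2}}<\dots<y_{a_{l+N+1}}.
\]
For the loops with a fixed base, these are the open cells of the bi-barycentric subdivision of \cite{CDX}. A point of $\Delta^\circ$ with distinct coordinates lies in exactly one of them.

\begin{cor}\label{hol-degree}
The map $\hol_q:\cK(Z_J)^\circ\to\Delta_q$ is proper of degree $\pm1$. For fixed orientations of $\cK(Z_J)$ and $\Delta$, loops which differ by a square have opposite degrees.
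\end{cor}

\begin{proof}
The inequalities defining $\Delta_q$ say that all compact curves have positive area. So the first claim is Lemma \ref{degree}. Exchanging two labels composes $\hol_q$ with a transposition of barycentric coordinates.
\end{proof}

\begin{lemma}\label{degenerate}
Let $q$ and $q'$ be paths as in \eqref{Bq}, of length at least three, which differ by a square at $j$. Let $g$ tend to an interior point of the facet of $M^{j-1}_{j+1}$. Then $B_q(g)$ converges to a pair of rigid connections on $Z_{J\setminus\{j\}}$ and $Z_{\{j-1,j,j+1\}}$, and the first of them is the same for $q$ and $q'$.
\end{lemma}

\begin{proof}
Abelian solutions lose no energy to bubbles or necks. So the limits are the ASD connections on the restrictions of the $L_r$. In the ruled case the numbers $\omega(e_j)/\omega(\ff)$ have positive limits, so the holonomy stays in $\Delta^\circ$. The two values of $I$ therefore have sum zero, and both vanish by Corollary \ref{rigid}. The divisors defining $L_r$ for $q$ and $q'$ differ by multiples of $e_j-e_{j+1}=\pm\Sigma_j$, and this curve does not meet $Z_{J\setminus\{j\}}$.
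\end{proof}

\section{Floer Homology and the Surgery Polygon}\label{floer}

\subsection{Perturbations, Compactness and Gluing}

Fix perturbations defining the Floer complexes. On each $W_J$, for each cycle obtained by restriction from a path, we consider the ASD equation over the family of Proposition \ref{families}. We add holonomy perturbations supported in collars of the two admissible ends. They depend on the parameter, and near a face of $\cK(W_J)$ they are induced from the pieces. They depend on the cycle only through the integers $s_j$, $j\in J$, and they agree for $J$ and $J+N+1$. The toric pieces carry no perturbation.

All solutions on $W_J$ are irreducible. A {\it class} $p$ is a homotopy class of connections with fixed limits on the ends. We use the following standard results; see \cite{Do,MMR,Ta}, and for higher rank \cite{Kr,KM}, \cite[Section 6]{DX} and \cite[Subsections 5.1, 7.2 and 7.5]{CDX}. None of them restricts $N$.

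\medskip\noindent{\it Compactness.}
A sequence of solutions in a class $p$ has a subsequence converging to a broken solution. This consists of a point of $\cK(W_J)$, solutions on the corresponding pieces, strings of non-constant solutions on the cylinders over the cuts and ends, and $b\ge0$ bubbles. Adjacent limits agree, and
\begin{equation}\label{additivity}
 \ind(p)=\sum_A\ind(A)+\sum_BI(B)+4Nb.
\end{equation}
Here $A$ runs over the components on the pieces $W_{J'}$ and on the cylinders $\R\times Y_j$, and $B$ runs over those on the toric pieces and on the cylinders $Z_{j,k}$. Only finitely many classes with index below a given bound contain solutions, when the limit in $\Delta$ is allowed to vary within a class.

\medskip\noindent{\it Transversality.}
A generic perturbation makes the parametrized moduli spaces on $W_J$ regular, of dimension $\ind(p)+|J|-2$. If they are already regular near the boundary of $\cK(W_J)$, the perturbation need not be changed near the boundary. On $V_l$, the solutions with limit in an open face $\Gamma$ of $\Delta$ form regular moduli spaces of dimension $\ind+\dim\Gamma$. Their limit maps can be made transverse to countably many given smooth maps.

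\medskip\noindent{\it Gluing.}
Two isolated regular solutions with a common irreducible limit glue to exactly one end of a regular 1-dimensional moduli space. (On a cylinder, isolated means isolated modulo translation.) The same holds for an isolated regular solution $A$ and a rigid connection $B$ with a common limit $\eta$ on a cut $M^j_k$, in either of two situations:
\begin{itemize}
\item $M^j_k$ is a lens space, and the piece carrying $B$ has a single metric;
\item $M^j_k=S^1\times S^2$, $\eta\in\Delta^\circ$, and the limit of $B$ is a local diffeomorphism as a function of the metric parameter.
\end{itemize}
There is no obstruction because $\widehat\cD_B$ is surjective, and no gluing parameter because $\Gamma_B=\Gamma_\eta$.

\medskip
We first choose the perturbations on the manifolds $V_l$. Every solution there has index at least $1-N$. Those of index $1-N$ have limits in $\Delta^\circ$. They form a finite set $\mathcal M(V_l)$, by compactness and Corollary \ref{rigid}. We arrange that their limits are regular values of all the maps $\hol_q$ and have rationally independent coordinates.

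Define the {\it excess} of a class on $W_J$ to be
\[
 \ex(p)=\ind(p)+\ell(J)-1,
\]
and put $\ell=0$ for a cylinder $\R\times Y_j$. For full $J$, this is the expected dimension.

\begin{prop}\label{ends}
The perturbations on the remaining $W_J$ can be chosen so that all solutions of excess at most one are regular. For a path $q$, with the limit $\chi$ on $M^N_{N+1}$ if that end is present, the moduli spaces of excess zero are then finite. Those of excess one are 1-manifolds whose ends correspond bijectively to the following pairs:
\begin{itemize}
\item[(a)] solutions of excess zero for $q_1$ and $q_2$, where $q$ is $q_1$ followed by $q_2$, and a path of length zero stands for Floer trajectories;
\item[(b)] an isolated solution on $W_{J\setminus\{j\}}$ and the rigid connection on $Z_{\{j-1,j,j+1\}}$, with equal limits, where the edges $j$ and $j+1$ are ordinary;
\item[(c)] if $q$ is a loop, an element of $\mathcal M(V_l)$ with limit $\beta$, and a connection $B_q(g)$ with $\hol_q(g)=\beta$.
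\end{itemize}
\end{prop}

\begin{proof}
We use induction on $|J|$. Consider a broken solution of excess at most one over the boundary of $\cK(W_J)$, with arbitrary limits on the middle ends. Equation \eqref{additivity} becomes
\[
 \ex(p)+1=\sum_A\big(\ex(A)+1\big)+\sum_BI(B)+4Nb.
\]
A Floer trajectory has $\ex(A)\ge0$. A solution on $V_l$ has $\ex(A)\ge1$, with equality only on $\mathcal M(V_l)$. On any other piece $W_{J'}$, the inductive hypothesis gives
\[
 \ex(A)\ge\min\big(2,\ \ell(J')+1-|J'|\big).
\]
The last expression counts the indices that $J'$ lacks in order to be full. By Corollary \ref{rigid}, there are therefore no bubbles and no components on cylinders $Z_{j,k}$.

If there are two components $A$, both have excess zero. Their index sets are full, so there is no toric piece, and we are in the situation of (a). If there is only one, there must be a toric piece. Then $\ex(A)=1$ and all the $B$ are rigid. One possibility is that $J$ is full and $J'=J\setminus\{j\}$. The other is that $A\in\mathcal M(V_l)$. In that case the adjacent toric piece is full by Corollary \ref{irrational}, and Proposition \ref{classify}(iii) puts us in the situation of (c).

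In each case $\ex(p)=1$ and the gluing theorem applies. So the solutions of excess at most one are regular near the boundary of $\cK(W_J)$, and transversality completes the induction. The same count now applies over the interior of $\cK(W_J)$, where it only allows a Floer trajectory to break off as in (a).

It remains to examine the case $J'=J\setminus\{j\}$. If both edges at $j$ are ordinary, the rigid connection is unique by Proposition \ref{classify}(i). Otherwise $M^{j-1}_{j+1}$ has order $N-1$, by \eqref{dets}. A flat connection $\eta$ of rank $N$ on it has a repeated summand, so $\Gamma_\eta$ is not abelian. A rigid connection $B$ with inner limit $\chi$ would have $\Gamma_\eta=\Gamma_B\subseteq\Gamma_\chi$. This is impossible, because $\Gamma_\chi$ is a torus.
\end{proof}

\subsection{Orientations}

We recall the standard properties of determinant lines \cite{Do87,Do,Kr,KM}. The line $\det\cD_A$ is orientable over each class. (For middle ends, cap them off with fixed connections and use that the stabilizers are connected.) Gluing of determinant lines is associative, and exchanging two factors introduces the sign $(-1)^{ii'}$, where $i$ and $i'$ are their indices. Classes with the same limits differ by adding instantons. This identifies their orientations, compatibly with all gluings.

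For each admissible pair, adjoin a base point to the critical set: any connection, with a self-adjoint term of order zero which makes its extended Hessian invertible. This makes the discussion meaningful even if there are no critical points. Orient one class on the cylinder from the base point to each critical point. Gluing and adding instantons then orient all classes on the cylinder, compatibly with gluing.

Fix the limits on the middle ends of $W_J$. An orientation of all the classes on $W_J$ is {\it coherent} if it is compatible with gluing cylinders at both admissible ends. There are exactly two coherent orientations, determined by their value on one class between base points. On $V_l$ we let the middle limit vary in $\Delta^\circ$ and require continuity. Coherent orientations glue along vertical cuts to coherent orientations. Choose one for each edge, periodically. We obtain a coherent orientation $o_q$ for each path $q$.

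Suppose that $B_q(g)$ is defined, and that $J=\{l,\dots,k\}$. Since $\widehat\cD_{B_q(g)}$ is invertible, gluing it in does not change determinant lines. Hence $o_q$ induces a coherent orientation $\bar o_q$ on $W_{\{l,k\}}$. By continuity it is independent of $g$. If $q$ and $q'$ are the two paths of length two around a square $\square$, define $\varepsilon(\square)=\pm1$ by
\begin{equation}\label{square}
 \bar o_{q'}=\varepsilon(\square)\,\bar o_q.
\end{equation}

\begin{lemma}\label{signs}
\begin{itemize}
\item[(i)] If two paths differ by the square $\square$ at $j$, then the orientations that they induce on $W_{J\setminus\{j\}}$ differ by $\varepsilon(\square)$.
\item[(ii)] If $B_q$ is defined for such paths, then \eqref{square} holds for them.
\item[(iii)] The function $\varepsilon$ is a 2-cocycle on the cube $[0,1]^N$. The orientations of the edges can be chosen so that $\varepsilon=-1$ on every square.
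\end{itemize}
\end{lemma}

\begin{proof}
For (i), cut along $Y_{j-1}$ and $Y_{j+1}$ and use associativity. For (ii), move $g$ towards the facet in Lemma \ref{degenerate}. This shows that $\bar o_q$ can be obtained in two steps. The first passes from $W_J$ to $W_{J\setminus\{j\}}$, as in (i). The second removes a rigid connection on $Z_{J\setminus\{j\}}$, which is the same for $q$ and $q'$.

The six paths across a 3-dimensional face form a hexagon, in which neighbors differ by a square. Each of the six squares occurs once. By (ii), the product of their signs is $1$, so $\varepsilon$ is a cocycle. Since six is even, $-\varepsilon$ is also a cocycle, and hence it is the coboundary of a function on the edges. Change the orientations of the edges by this function.
\end{proof}

From now on we assume that $\varepsilon=-1$.

\subsection{Proof of Theorem \ref{main}}

\subsubsection*{The Maps $f_q$}

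Let $q$ have length $m\ge1$ and initial index $l$. Near the vertex of $\cK(W_J)$ at which all vertical cuts are stretched, the positions of the $m$ edges along $\R$ are coordinates on $\R\times\cK(W_J)$. Their differences are the neck lengths. These coordinates and $o_q$, in this order, orient $\R\times\mathcal M_q$, where $\mathcal M_q$ is any of the moduli spaces for $q$ in Proposition \ref{ends}. For $m=0$, interpret $\R\times\mathcal M_q$ as a space of parametrized Floer trajectories.

Let $\tilde f_q$ be the map of Floer complexes given by the signed count of solutions of excess zero. It is the differential $d$ for $m=0$, and the cobordism map for $m=1$. Put
\[
 f_q=(-1)^{l+m(m-1)/2}\tilde f_q.
\]

Consider an end of type (a), where $q_i$ has length $m_i$. Gluing identifies $(\R\times\mathcal M_{q_1})\times(\R\times\mathcal M_{q_2})$ locally with $\R\times\mathcal M_q$. To compare orientations, we move the $m_2$ parameters of $q_2$ past an operator of index $1-m_1$. So these ends contribute $(-1)^{(1-m_1)m_2}\tilde f_{q_2}\tilde f_{q_1}=(-1)^mf_{q_2}f_{q_1}$. Counting all the ends gives
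\begin{equation}\label{relation}
 \sum_{q=q_1q_2}f_{q_2}f_{q_1}=\pm(\text{signed count of the ends of types (b) and (c)}),
\end{equation}
with a sign that depends only on $J$.

Sum \eqref{relation} over all paths with given endpoints. For each $j$, the ends of type (b) are paired by exchanging the labels $a_j$ and $a_{j+1}$. The two paths give the same cycle, metrics, perturbations and flat limits on $W_{J\setminus\{j\}}$. They give opposite orientations, by Lemma \ref{signs}. So the ends of type (b) cancel.

Now put $C=C_0\oplus\dots\oplus C_N$. Let $D$ be the sum of the $f_q$ over the paths with indices at most $N$, including those of length zero. The corresponding sum over the paths with indices greater than $N$ is $D'=(-1)^{N+1}D$. Let $H$ be the sum over the paths containing the connecting edge.

We have shown that $D^2=0$, and that $\Phi=D'H+HD$ is filtered. Ends of type (c) occur only for loops, so $\Phi^l_l$ preserves each summand $\fC^N_*(Y_l,\gamma_S)$. On this summand it is, up to sign, the count $\Phi_S$ of the ends of type (c) for all loops based at $S$.

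\subsubsection*{The Contribution of the Loops}

Fix an orientation of $\Delta$. For $A\in\mathcal M(V_l)$ with limit $\beta$, the operator $\cD_A$ is injective. Varying $\beta$ gives an isomorphism $T_\beta\Delta\to\operatorname{coker}\cD_A$. So a coherent orientation $\bar o$ on $V_l$ gives $A$ a sign $\operatorname{sign}(A,\bar o)$.

Consider the end given by $(A,B_q(g))$. Since $\widehat\cD_{B_q(g)}$ is invertible, the glued operator is injective, with cokernel identified with that of $\cD_A$. The sign of the end is determined by the derivative of the equation with respect to $g$, as a map to this cokernel. The connections $B_q(g)$ solve the equation for all $g$. Cutting off their derivative in $g$ on the side of $V_l$ therefore shows that, for a long neck, this map approaches the composite of $d\hol_q$ with $T_\beta\Delta\to\operatorname{coker}\cD_A$. Up to a sign depending only on $J$, the end thus counts as
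\[
 \operatorname{sign}(A,\bar o_q)\cdot\operatorname{sign}\det(d_g\hol_q).
\]

The point $\beta$ lies in $\Delta_q$ for exactly one loop $q$ based at $S$. Summing over $g$, the total contribution of $A$ is $\operatorname{sign}(A,\bar o_q)\deg(\hol_q)$. Changing $q$ by a square reverses $\bar o_q$ by Lemma \ref{signs}, and it reverses the degree by Corollary \ref{hol-degree}. Hence $\bar o=\deg(\hol_q)\,\bar o_q$ is independent of $q$. We conclude that $\pm\Phi_S$ is the count of $\mathcal M(V_l)$ with the single coherent orientation $\bar o$.

As in \cite{CDX}, we evaluate this count by filling in the middle end of \eqref{V} with $S^1\times D^3$. The result is $(\R\times Y_l,\R\times\gamma_S)$. An ASD connection on $S^1\times D^3$ with limit $\beta$ has integral energy $\kappa\ge0$, and $I=4N\kappa+h^0(\beta)\ge N-1$. Equality holds exactly for the flat connections with $\beta\in\Delta^\circ$. These are unobstructed, have stabilizer $\Gamma_\beta$, and are parametrized by their limits.

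By \eqref{additivity} and Corollary \ref{rigid}, when the neck is infinite there are no solutions of negative index. Those of index zero are the elements of $\mathcal M(V_l)$, each paired with its flat extension. Gluing identifies them with the solutions of index zero for a long finite neck.

The flat extension has kernel $T_\beta\Delta$, of dimension $N-1$. So the orientation induced by $\bar o$ on $\R\times Y_l$ becomes coherent after multiplication by $G^{N-1}$ at the outgoing end, where $G=(-1)^{\deg}$ for a mod $2$ grading of the Floer complex. The cobordism map of a product is chain homotopic to the identity, and therefore
\[
 G^{N-1}\Phi_S=\pm1+dh_S+h_Sd
\]
for some $h_S$. Equivalently,
\[
 \Phi_S=\pm G^{N-1}+(-1)^{N+1}d\,(G^{N-1}h_S)+(G^{N-1}h_S)\,d.
\]
The diagonal terms of $D$ and $D'$ on this summand are $(-1)^ld$ and $(-1)^{l+N+1}d$. So we can add $\pm G^{N-1}h_S$ to $H$, for each $S$, in such a way that the diagonal blocks of $\Phi$ become $\pm G^{N-1}$. The map $\Phi$ remains filtered, and $H^N_0$ is unchanged. Lemma \ref{detect} now gives the exact $(N+1)$-gon, with the stated maps between consecutive vertices. \qed

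\subsection{Proof of Theorem \ref{growth}}\label{proof-growth}

Now $Y_n$ again denotes the filling along $\lambda+n\mu$, for every $n\in\Z$. To $x=(x_a)_{a\in[N]}\in\Z^N$, associate the pair
\[
 \big(Y_{n(x)},\,w+s(x)K_{n(x)}\big),\qquad n(x)=\sum_ax_a,\quad s(x)=\sum_aa\,x_a.
\]
Consider the increasing lattice paths which use each coordinate direction at most once. Each of them lies in a unit cube. Such a cube differs from the one treated above in two ways: $\lambda$ is replaced by $\lambda+n(x)\mu$, and $s(x)$ is added to all the $s_j$. The second change affects only the principal divisor in \eqref{divisor}. So all our arguments apply to each cube. The inductive choices of metrics and perturbations depend only on $J$ and the $s_j$, and we make them for all these paths at once.

We can also make the choices periodic. Take the bundle
\[
 E=\bigoplus_{r\in[N]}L\Big(\sum_j\Big\lfloor\frac{s_j+r}{N}\Big\rfloor\Sigma_j\Big),
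\]
with the first summand twisted by $L(\R\times w)$. It has the required determinant, and adding $N$ to all the $s_j$ tensors it with a line bundle. So all data, including the orientations of the edges, can be taken invariant under the lattice $\Lambda=N\cdot\{x\mid n(x)=0\}$.

The cocycle $-\varepsilon$ of Lemma \ref{signs} then defines a class in $H^2(\R^N/\Lambda;\Z/2)$. This cohomology ring is generated in degree one, so the class vanishes on the cover $\R^N/2\Lambda$. Hence we can arrange $\varepsilon=-1$ with orientations that are invariant under $2\Lambda$.

Let $M$ be the direct sum of the Floer complexes over $\F$, for $x\in\Z^N/2\Lambda$, graded by $n(x)$ and $s(x)$ mod $N$. Each pair $(Y_n,w+sK_n)$, $s\in[N]$, occurs $(2N)^{N-1}/N$ times. Let $f_S$ be the sum of the $f_q$ over the paths whose set of labels is $S$. The complex in Lemma \ref{hilbert} is the direct sum of the complexes $(C,D)$ of the unit cubes. For each cube, the given choices extend by induction to the paths through the connecting edge. So these complexes are acyclic, by the proof of Theorem \ref{main}.

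Lemma \ref{hilbert} now proves the claim for $n\gg0$. For $n\ll0$, apply it to $(-\cY,\lambda,-\mu)$, and use that reversing the orientation dualizes Floer homology. \qed

\end{document}
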